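\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm*}{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\GG}{GG}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\PU}{PU}

\title[The diagonal covering is $1$-convex]{K\"ahler hyperbolicity in rank one:\\ the diagonal covering is $1$-convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a K\"ahler hyperbolic manifold with Gromov hyperbolic fundamental group, for instance a compact K\"ahler manifold homotopy equivalent to a closed negatively curved manifold. We prove that the covering of $X\times X$ defined by the diagonal subgroup is strongly pseudoconvex. It follows that negatively twisted jet differentials of some fixed order have no common zero on the regular jets of $X$. For this class of manifolds, this is a positive form of M. Gromov's question on the ampleness of the cotangent bundle, although that bundle need not be nef.
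\end{abstract}

\maketitle

\section{Introduction}

When he introduced K\"ahler hyperbolic manifolds, M. Gromov proved that they are projective of general type, and he asked about two stronger properties \cite[p.~267]{Gro91}: the ampleness of the canonical bundle, and that of the cotangent bundle. Recall that a compact K\"ahler manifold $X$ is \emph{K\"ahler hyperbolic} if some K\"ahler form on $X$ has a bounded primitive on the universal covering $\tilde X$.

The canonical bundle is indeed ample \cite{CY18}. For the cotangent bundle, a product of two curves is a counterexample, and passing to higher order jets does not help. To make this precise, fix an ample line bundle $A$ on $X$, and let $E^{\GG}_{k,m}$ be the bundle of Green--Griffiths jet differentials of order $k$ and weighted degree $m$. A jet of a curve $f\colon(\C,0)\to X$ is \emph{regular} if $f'(0)\ne0$. By the \emph{Green--Griffiths locus} $\GG(X)$ we mean the set of points at which, for every $k$, some regular $k$-jet is annihilated by all global sections of all the bundles $E^{\GG}_{k,m}\otimes A^{-1}$. It is empty when $\Omega^1_X$ is ample. Diverio and Rousseau \cite{DR15} showed that $\GG(X)=X$ if $X$ is a nontrivial product or a quotient of a bounded symmetric domain of rank at least two.

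These are higher rank phenomena, so it is natural to take up the question when $\Gamma=\pi_1(X)$ is Gromov hyperbolic. For such a group, $X$ is K\"ahler hyperbolic exactly when some K\"ahler class vanishes on $\pi_2(X)$, see \cite[Section~2]{BCDT24}. This covers all compact K\"ahler manifolds with the homotopy type of a closed negatively curved Riemannian manifold. No curvature condition is imposed on a K\"ahler metric, and no linear representation of $\Gamma$ is given, so the methods of \cite{BKT13} do not apply. We shall work instead with the following covering.

\begin{defn}
The \emph{diagonal covering} of $X\times X$ is $Y_X=\Gamma\backslash(\tilde X\times\tilde X)$, where $\Gamma$ acts diagonally.
\end{defn}

The diagonal lifts to a submanifold $\Delta\simeq X$ of $Y_X$, with normal bundle $T_X$. Recall that a complex manifold is \emph{$1$-convex}, or strongly pseudoconvex, if it is a proper modification of a Stein space at finitely many points. Its compact irreducible subvarieties of positive dimension then fill a compact analytic subset, called the \emph{exceptional set}. By Grauert's criterion, $\Omega^1_X$ is ample if and only if the total space of $T_X$ is $1$-convex with the zero section as exceptional set. We show that $1$-convexity always holds for $Y_X$, of which $T_X$ is the linearization along $\Delta$.

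\begin{mainthm*}
Let $X$ be a K\"ahler hyperbolic manifold whose fundamental group $\Gamma$ is Gromov hyperbolic. Then $Y_X$ is $1$-convex. So is $\Lambda\backslash\tilde X$, for every quasiconvex subgroup $\Lambda<\Gamma$.
\end{mainthm*}

For curves and ball quotients, $Y_X$ is a disc or ball bundle. Its function theory was studied by Diederich--Ohsawa \cite{DO85}, Adachi \cite{Ada21} and Lee--Seo \cite{LS23}, and the last two papers relate it to symmetric differentials. The second assertion was known for the ball and for negatively curved K\"ahler metrics, see \cite{DK20,Sar24}. In all these cases plurisubharmonic functions come from the curvature. Here they come from the following criterion, which involves no assumption on the group.

\begin{thm}\label{thm:criterion}
Let $M$ be a connected covering of a compact K\"ahler manifold, and $\omega$ the lifted K\"ahler form. Suppose that there are a bounded smooth real $1$-form $\beta$ on $M$ and a compact set $K\subset M$ such that
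\begin{equation}\label{eq:hyp}
(d\beta)^{1,1}\ge\omega\quad\text{on }M\setminus K.
\end{equation}
Then $M$ is $1$-convex.
\end{thm}

To prove it, we consider the largest $t\omega$-plurisubharmonic function below a fixed obstacle. We show that halving $t$ changes this function by $O(t|\log t|)$, uniformly on $M$. This lets us pass to the limit $t=0$ without losing the shape of the function.

\smallskip

In the three corollaries below, $X$ is as in the Main Theorem and has positive dimension. The first one is the announced ampleness statement.

\begin{cor}\label{cor:jets}
There is an integer $k$ such that the global sections of the bundles $E^{\GG}_{k,m}\otimes A^{-1}$, $1\le m\le k$, have no common zero among the regular $k$-jets of $X$. In particular, $\GG(X)=\emptyset$.
\end{cor}

In order one, positivity holds along every subvariety and every foliation.

\begin{cor}\label{cor:big}
Let $V$ be a projective manifold, $f\colon V\to X$ a morphism which is generically finite onto its image, and $\mathcal F\subset T_V$ a possibly singular foliation of positive rank. Then $(S^m\mathcal F^*)^{**}\otimes f^*A^{-1}$ has a nonzero section for some $m\ge1$. In particular, the tautological line bundle of $\Omega^1_V$ is big, and every foliation by curves on $V$ has big canonical bundle.
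\end{cor}

The compactness of the exceptional set also gives uniform rigidity statements.

\begin{cor}\label{cor:rigid}
\begin{itemize}
\item[(i)] There is an integer $d$, depending only on $X$, such that for every compact connected complex manifold $V$ each homotopy class of maps $V\to X$ contains at most $d$ nonconstant holomorphic maps.
\item[(ii)] Let $\Lambda<\Gamma$ be quasiconvex of infinite index. A single proper subvariety of $X$ contains the images of all nonconstant holomorphic maps $f\colon V\to X$, with $V$ as in \textup{(i)}, such that $f_*\pi_1(V)$ is conjugate into $\Lambda$. If such an $f$ is an embedding, the tautological line bundle of its conormal bundle is big.
\end{itemize}
\end{cor}

In Section \ref{sec:examples} we show that $\Omega^1_X$ need not be nef, that the exceptional set of $Y_X$ can be larger than $\Delta$, and that the order $k$ in Corollary \ref{cor:jets} is not bounded in terms of $\Gamma$ and $\dim X$.

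Our method does not reach arbitrary fundamental groups, nor the weakly K\"ahler hyperbolic manifolds of \cite{BDET24,BCDT24}. For the latter, all entire curves lie in the degeneracy set $Z_X$ \cite{BDET24}, and Remark \ref{rem:birational} is a first case of the following.

\begin{quest}
Does $\GG(X)\subset Z_X$ hold for every weakly K\"ahler hyperbolic manifold with Gromov hyperbolic fundamental group?
\end{quest}

\section{Tools}

In the first three subsections, $(M,\omega)$ is a connected covering of a compact K\"ahler manifold of dimension $n$. We write $dd^c=\frac i\pi\partial\bar\partial$, we abbreviate plurisubharmonic to psh, and $B(y,r)$ denotes a geodesic ball.

\subsection{Poles and cut-off functions}\label{sub:poles}

Since the base is compact, each $x\in M$ is the centre of a holomorphic chart $z\colon U_x\to\{|z|<4\}$ in which $\omega$ is equivalent to the Euclidean form and has a potential bounded in $C^1$, all bounds being uniform in $x$. Fix a smooth function $\vartheta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1/4]$ and supported in $[0,1/2)$. For a small $c>0$ independent of $x$, the function
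$$
\ell_x=c\,\vartheta(|z|)\log|z|\le0,
$$
extended by zero, is $\omega$-psh on $M$. For $R\ge1$ large enough that $e^{-R/c}<1/4$, the function $w=\max\{\ell_x/R,-1\}$ is $\omega$-psh and satisfies
\begin{equation}\label{eq:ball}
\int_{\{|z|\le e^{-R/c}\}}(\omega+dd^cw)^n\ge(c/R)^n,
\end{equation}
because the Monge--Amp\`ere measure of $\max\{\log|z|,-R/c\}$ is a probability measure on the sphere $|z|=e^{-R/c}$.

Smoothing the distance to a point with a partition of unity lifted from the base, we get an exhaustion $\rho\ge0$ with $d\rho$ and $dd^c\rho$ bounded. The functions $-Q\,\vartheta(\rho/R)$, with $R$ large, then give the following.

\begin{lem}\label{lem:cutoff}
For every compact $L\subset M$ and every $Q>0$ there is a smooth compactly supported $\omega$-psh function $M\to[-Q,0]$ equal to $-Q$ on $L$.
\end{lem}

\subsection{Pluripotential theory}\label{sub:pluri}

We use the Bedford--Taylor calculus for bounded quasi-psh functions, see \cite{BT82,BT87,GZ17}. Call a current \emph{admissible} if it is a product of currents $t\omega+dd^cv$, with $v$ bounded and $t\omega$-psh. We need three standard facts.

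\begin{itemize}
\item[(P1)] \emph{Comparison principle.} Let $u,v$ be bounded and $t\omega$-psh, with $\{u<v\}$ relatively compact, and let $T$ be admissible of bidimension $(k,k)$. Then
$$
\int_{\{u<v\}}(t\omega+dd^cv)^k\wedge T\le\int_{\{u<v\}}(t\omega+dd^cu)^k\wedge T.
$$
\item[(P2)] \emph{Envelopes.} If $h$ is bounded and continuous, the supremum $u$ of the $t\omega$-psh functions below $h$ is $t\omega$-psh, and $(t\omega+dd^cu)^n=0$ on the open set $\{u<h\}$.
\item[(P3)] \emph{Chern--Levine--Nirenberg inequality.} If $\varphi$ is $\omega$-psh and $|\varphi|\le Q$, with $Q\ge1$, the mass of $(\omega+dd^c\varphi)^n$ on the unit ball of any chart $U_x$ is at most $CQ^n$, where $C$ depends only on $(M,\omega)$.
\end{itemize}

Hypothesis \eqref{eq:hyp} will be used only through the next inequality. It is Gromov's integration by parts \cite{Gro91}, performed on a closed positive current.

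\begin{lem}\label{lem:energy}
Assume \eqref{eq:hyp}. There is $C_0>0$ such that
$$
\int_M(e^{a\psi}-1)^2\,\omega\wedge T\le-C_0\,a\int_M(e^{2a\psi}-1)\,dd^c\psi\wedge T
$$
for every $a>0$, every admissible $T$ of bidimension $(1,1)$, and every difference $\psi$ of bounded quasi-psh functions which has compact support in $M\setminus K$.
\end{lem}

\begin{proof}
Put $g=e^{a\psi}-1$. Both $g$ and $g^2$ are locally differences of bounded psh functions. The chain rule, Stokes' formula and the Cauchy--Schwarz inequality against $T$ hold for such functions, by monotone approximation \cite{BT87}. Since $T$ is closed, positive and of bidimension $(1,1)$,
\begin{align*}
\int g^2\,\omega\wedge T&\le\int g^2\,d\beta\wedge T=-2\int g\,dg\wedge\beta\wedge T\\
&\le C\,\|\beta\|_\infty\Bigl(\int dg\wedge d^cg\wedge T\Bigr)^{1/2}\Bigl(\int g^2\,\omega\wedge T\Bigr)^{1/2},
\end{align*}
with $C$ universal. Hence $\int g^2\,\omega\wedge T\le C^2\|\beta\|^2_\infty\int dg\wedge d^cg\wedge T$. To conclude, write $dg\wedge d^cg=\frac a2\,d(e^{2a\psi}-1)\wedge d^c\psi$ and integrate by parts.
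\end{proof}

\subsection{Regularization at an exponentially small scale}

The following is a quantitative form of the gluing procedure of B\l ocki and Ko\l odziej \cite{BK07}.

\begin{lem}\label{lem:reg}
There is $C_1>0$ with the following property. Let $Q\ge1$, let $0<r\le e^{-C_1Q}$, and let $\varphi\colon M\to[-Q,0]$ be $\omega$-psh. Then there is a continuous $2\omega$-psh function $\hat\varphi$ such that
$$
\Bigl|\hat\varphi(y)-\sup_{B(y,r)}\varphi\Bigr|\le1\quad\text{for all }y\in M.
$$
\end{lem}

\begin{proof}
Write $\varphi^r(y)=\sup_{B(y,r)}\varphi$. Choose a locally finite family of charts $U_x$ whose unit balls cover $M$. For a small uniform $\varepsilon\in(0,1)$, each chart carries a smooth $\omega$-psh function $\eta\le0$ with $\eta=0$ on $\{|z|\le1\}$ and $\eta=-3\varepsilon$ on $\{|z|\ge2\}$.

In one of these charts, let $p$ be the potential of $\omega$ and put $v=\varphi+p$. For $|z|<3$ and $0<s\le1/2$ set $v_s(z)=\sup_{|\zeta-z|\le s}v(\zeta)$. This function is continuous and psh in $z$, and it is increasing and convex in $\log s$.

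There is a uniform $\lambda\ge2$ such that, for $r$ small, $B(y,r)$ lies between the coordinate balls of radii $r/\lambda$ and $\lambda r$ centred at $y$. Thus both $v_r(y)$ and $\sup_{B(y,r)}v$ lie between $v_{r/\lambda}(y)$ and $v_{\lambda r}(y)$. By convexity,
$$
v_{\lambda r}-v_{r/\lambda}\le\frac{2\log\lambda}{\log(\lambda/2r)}\,(v_{1/2}-v_{r/\lambda})\le\frac{CQ}{|\log r|}.
$$
The potential $p$ varies by $O(r)$ on $B(y,r)$. So, if $C_1$ is large enough, we have $|v_r-p-\varphi^r|\le\varepsilon$ on $\{|z|<3\}$.

Let $\hat\varphi(y)$ be the maximum of $(v_r-p+\eta)(y)$ over the charts in which $|z(y)|<3$. Each term is continuous, $2\omega$-psh, and at most $\varphi^r+\varepsilon$. A term with $|z(y)|\ge2$ is at most $\varphi^r(y)-2\varepsilon$, while a term with $|z(y)|\le1$ is at least $\varphi^r(y)-\varepsilon$. Hence no term contributes near the boundary of its domain, and $\hat\varphi$ has the required properties.
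\end{proof}

\subsection{Hyperbolic groups and primitives at infinity}

For a countable group $G$, let $\Prob(G)$ be the set of finitely supported probability measures on $G$. We give it the $\ell^1$-distance and the action of $G$ by left translations. The property of hyperbolic groups that we need is Ozawa's bi-exactness.

\begin{prop}[{\cite[Section 5.3 and Proposition 15.2.3]{BO08}}]\label{prop:ozawa}
If $\Gamma$ is Gromov hyperbolic, there is a map $\mu\colon\Gamma\to\Prob(\Gamma)$ such that, for all $s,t\in\Gamma$,
$$
\lim_{g\to\infty}\|\mu(sgt)-s\mu(g)\|=0.
$$
\end{prop}

Finite supports are not required in \emph{loc.\ cit.}, but they are obtained by truncating each $\mu(g)$. The next lemma turns such a map into a primitive near infinity.

\begin{lem}\label{lem:average}
Let $\tilde N\to N$ be a connected Galois covering, with group $G$, of a compact K\"ahler manifold. Suppose that $\omega=d\beta_0$ on $\tilde N$, with $\beta_0$ bounded. Let $H<G$, and let $m\colon G\to\Prob(G)$ be a map such that
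\begin{itemize}
\item[(a)] $m(hg)=hm(g)$ for all $h\in H$ and $g\in G$;
\item[(b)] for each $s\in G$, $\|m(gs)-m(g)\|\to0$ as $Hg\to\infty$ in $H\backslash G$.
\end{itemize}
Then $M=H\backslash\tilde N$ satisfies \eqref{eq:hyp}.
\end{lem}

\begin{proof}
Choose a smooth compactly supported $\chi\ge0$ on $\tilde N$ whose translates $\chi_g=\chi\circ g^{-1}$ sum to $1$. Set
$$
\beta_g=\sum_{\gamma\in G}m(g)(\gamma)\,(\gamma^{-1})^*\beta_0,\qquad\beta'=\sum_{g\in G}\chi_g\,\beta_g.
$$
Each $\beta_g$ is a primitive of $\omega$ of norm at most $\|\beta_0\|_\infty$, so $\beta'$ is bounded. By (a), $(h^{-1})^*(\chi_g\beta_g)=\chi_{hg}\beta_{hg}$ for $h\in H$, so $\beta'$ descends to $M$.

Let $S$ be the finite set of those $s\in G$ for which $\supp\chi_s$ meets $\supp\chi$. Since $\sum_gd\chi_g=0$, on $\supp\chi_g$ we have
$$
d\beta'-\omega=\sum_{s\in S}d\chi_{gs}\wedge(\beta_{gs}-\beta_g).
$$
The norm of this form is at most $C\max_{s\in S}\|m(gs)-m(g)\|$, which tends to zero at infinity in $M$ by (b). We may therefore take $\beta=2\beta'$.
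\end{proof}

\section{Proof of Main Theorem}

We first prove the criterion, and then check that it applies to the two coverings.

\subsection{Proof of Theorem \ref{thm:criterion}}

We may suppose that $M$ is noncompact. By Narasimhan's solution of the Levi problem \cite{Nar62}, it suffices to find a continuous psh exhaustion of $M$ which is strictly psh outside a compact set.

Fix a smooth compactly supported $\kappa\colon M\to[0,1]$ equal to $1$ near $K$. Given $x\in M$ and $D\ge4$, consider the obstacle
$$
h=\max\{\ell_x-D\kappa,\,-D\}.
$$
Throughout the proof, $C$ denotes various constants which are \emph{independent of $x$, of $D$, and of the parameter $t$ introduced below}.

The function $h$ takes values in $[-D,0]$, has compact support, and equals $-D$ near $K\cup\{x\}$. Where $h>-D$ we have $\ell_x>-D$, so $h$ is Lipschitz with constant at most $e^{CD}$. For $t>0$ let
$$
u_t=\sup\{v\mid v\text{ is $t\omega$-psh on $M$ and }v\le h\}.
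$$
Then $-D\le u_t\le h$, and $u_t$ increases with $t$. By Lemma \ref{lem:cutoff}, applied with $L=\supp h$ and $Q=D/t$, each $u_t$ has compact support.

\smallskip
\noindent\emph{Step 1: doubling $t$ controls the supremum over a small ball.}
Put $r_t=e^{-C_2D/t}$. We choose $C_2\ge C_1$ so large that, for all $0<t\le2$, we have $|h(y)-h(y')|\le t$ whenever $d(y,y')<r_t$. This is possible, with $C_2$ independent of $x$ and $D$, by the Lipschitz bound.

Apply Lemma \ref{lem:reg} to $\varphi=u_t/t$, with $Q=D/t$ and $r=r_t$, and set $v_t=t(\hat\varphi-2)$. This function is continuous, $2t\omega$-psh, and at most $h$. Consequently
\begin{equation}\label{eq:spread}
\sup_{B(y,r_t)}u_t-3t\le v_t(y)\le u_{2t}(y)\qquad(y\in M,\ 0<t\le2).
\end{equation}

\smallskip
\noindent\emph{Step 2: an exponential estimate.}
Fix $0<t\le1/2$, and put
$$
Q=\frac Dt,\qquad\varphi=\frac{u_t}t,\qquad\varphi'=\frac{u_{8t}}t,\qquad\psi=\varphi'-\varphi\ge0.
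$$
Thus $\varphi$ is $\omega$-psh and $\varphi'$ is $8\omega$-psh. Both equal $-Q$ near $K$, so $\psi$ has compact support in $M\setminus K$. Write
$$
\alpha=\omega+dd^c\varphi,\qquad\mu_j=\alpha^j\wedge\omega^{n-j}\quad(0\le j\le n).
$$
We claim that, with $a=1/(28C_0)$,
\begin{equation}\label{eq:exp}
\int_{\{\psi>0\}}e^{2a\psi}\,d\mu_j\le CQ^n\qquad(0\le j\le n).
\end{equation}

We first bound the masses. Applying (P1) to $\varphi$ and $0$ gives $\mu_j(\varphi<0)\le\mu_{j+1}(\varphi<0)$ for $j<n$. By (P2), $\mu_n$ does not charge $\{\varphi<0\}\cap\{h=0\}$. The support of $h$ is covered by a bounded number of unit coordinate balls, so (P3) yields
\begin{equation}\label{eq:mass}
\mu_j(\psi>0)\le\mu_j(\varphi<0)\le\mu_n(\supp h)\le CQ^n.
\end{equation}

Now let $I_j=\int(e^{2a\psi}-1)\,d\mu_j$, which is finite. On $\{\psi>0\}$ we have $u_t<u_{8t}\le h$, hence $I_n=0$ by (P2). For $j<n$, apply Lemma \ref{lem:energy} to $T=\alpha^j\wedge\omega^{n-1-j}$. Since $-dd^c\psi\le\alpha+7\omega$, we get
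$$
\int(e^{a\psi}-1)^2\,d\mu_j\le C_0a\,(I_{j+1}+7I_j).
$$
Moreover, $e^{2a\psi}-1\le2(e^{a\psi}-1)^2+\mathbf 1_{\{\psi>0\}}$. Together with \eqref{eq:mass}, this gives
$$
I_j\le\tfrac1{14}I_{j+1}+\tfrac12I_j+CQ^n.
$$
By descending induction $I_j\le CQ^n$ for all $j$. Adding \eqref{eq:mass} proves \eqref{eq:exp}.

\smallskip
\noindent\emph{Step 3: the set where $\psi$ is large contains no small ball.}
We keep the notation of Step 2 and show that
\begin{equation}\label{eq:noball}
\inf_{B(y,r_t)}\psi\le C\log Q\qquad(y\in M).
\end{equation}
As in Ko\l odziej's capacity method \cite{Kol98}, we test with the comparison principle. The ball is exponentially small in $Q$, but its capacity is only polynomially small.

Take $R=CQ$ so large that the ball $\{|z|\le e^{-R/c}\}$ of the chart $U_y$ lies in $B(y,r_t)$, and let $w=\max\{\ell_y/R,-1\}$. Suppose that $\psi>s+1$ on $B(y,r_t)$, for some $s\ge0$. The set
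$$
S=\{\varphi<\varphi'+w-s\}=\{\psi+w>s\}
$$
contains $B(y,r_t)$ and is contained in the relatively compact set $\{\psi>s\}$. Both $\varphi$ and $\varphi'+w-s$ are $9\omega$-psh. Using \eqref{eq:ball}, (P1) and \eqref{eq:exp} in turn, we obtain
$$
(c/R)^n\le\int_S\bigl(9\omega+dd^c(\varphi'+w)\bigr)^n\le\int_{\{\psi>s\}}(\alpha+8\omega)^n\le CQ^ne^{-2as}.
$$
Hence $e^{2as}\le CQ^{2n}$. As $Q\ge8$, this proves \eqref{eq:noball}.

\smallskip
\noindent\emph{Step 4: passing to the limit.}
Let $y\in M$ and $0<t\le1/2$. By \eqref{eq:noball}, there is $y'\in B(y,r_t)$ with
$$
u_t(y')\ge u_{8t}(y')-Ct\log(D/t).
$$
We now use \eqref{eq:spread} twice. At $y$, with parameter $t$, it gives $u_{2t}(y)\ge u_t(y')-3t$. At $y'$, with parameter $4t$, it gives $u_{8t}(y')\ge u_{4t}(y)-12t$, because $r_t\le r_{4t}$. Therefore
$$
0\le u_{4t}-u_{2t}\le Ct\log(D/t)\quad\text{on }M.
$$
Summing over $t=2^{-k}$, $k\ge1$, we see that $u_t$ converges uniformly on $M$, as $t\to0$, to a function $u$ such that
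\begin{equation}\label{eq:limit}
u_2-C_3\log D\le u\le h,
\end{equation}
with $C_3$ independent of $x$ and $D$. The limit $u$ is psh and takes values in $[-D,0]$. It tends to zero at infinity, since each $u_t$ has compact support. It is continuous, since by \eqref{eq:spread} it is also the uniform limit of the $v_t$.

\smallskip
\noindent\emph{Step 5: strict plurisubharmonicity.}
Fix $D\ge4$ with $C_3\log D\le D-2$. Let $b$ be the function of Lemma \ref{lem:cutoff} for $L=\supp\kappa$ and $Q=D$; it does not depend on $x$. The function $\ell_x+b$ is $2\omega$-psh and at most $h$, so $u_2\ge\ell_x+b$.

For $x$ outside a compact set $K'$, the unit ball of $U_x$ does not meet $\supp b$. Then \eqref{eq:limit} gives $u\ge2-D$ on $\{1/2\le|z|<1\}$, whereas $u=-D$ near $x$. We may thus define
$$
u^x=\begin{cases}\max\{u,\,|z|^2+1-D\}&\text{on }\{|z|<1\},\\ u&\text{elsewhere.}\end{cases}
$$
This is a continuous psh function $M\to[-D,0]$, tending to zero at infinity and strictly psh in a neighbourhood of $x$.

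Choose a sequence $x_j\notin K'$ for which these neighbourhoods cover $M\setminus K'$, and put $\Phi=\sum_j2^{-j}u^{x_j}$. The series converges uniformly. So $\Phi$ is continuous and psh, tends to zero at infinity, and is strictly psh outside $K'$. It is negative by the maximum principle. The function $-\log(-\Phi)$ is the exhaustion we were looking for.\qed

\subsection{The two coverings}

Let $X$ and $\Gamma$ be as in the Main Theorem, and let $\omega$ be a K\"ahler form on $X$ with a bounded primitive on $\tilde X$. Take $\mu$ as in Proposition \ref{prop:ozawa}, and set
$$
\nu(g,g')=g\,\mu(g^{-1}g')\in\Prob(\Gamma).
$$
Then $\nu(\gamma g,\gamma g')=\gamma\,\nu(g,g')$ for all $\gamma\in\Gamma$. Moreover, for fixed $s,s'\in\Gamma$,
\begin{equation}\label{eq:nu}
\|\nu(gs,g's')-\nu(g,g')\|=\|\mu(s^{-1}g^{-1}g's')-s^{-1}\mu(g^{-1}g')\|\longrightarrow0
\end{equation}
as $g^{-1}g'\to\infty$.

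For the diagonal covering, take $N=X\times X$ with the product K\"ahler form, which has a bounded primitive on $\tilde X\times\tilde X$. Let $G=\Gamma\times\Gamma$, let $H$ be the diagonal subgroup, and put $m(g,g')=\nu(g,g')\otimes\nu(g,g')$. The map $(g,g')\mapsto g^{-1}g'$ identifies $H\backslash G$ with $\Gamma$. Hence the hypotheses of Lemma \ref{lem:average} follow from the equivariance of $\nu$ and from \eqref{eq:nu}. By Theorem \ref{thm:criterion}, $Y_X$ is $1$-convex.

Now let $\Lambda<\Gamma$ be quasiconvex. Choose a $\Lambda$-equivariant nearest point projection $\pi\colon\Gamma\to\Lambda$ for a word metric, and put $m(g)=\nu(\pi(g),g)$. This map is $\Lambda$-equivariant. Nearest point projections onto quasiconvex subsets of hyperbolic spaces are coarsely Lipschitz \cite[Chapter III.$\Gamma$.3]{BH99}. So, for fixed $s$, the elements $\pi(g)^{-1}\pi(gs)$ range over a finite set. If $\Lambda g\to\infty$, then $\pi(g)^{-1}g\to\infty$, and \eqref{eq:nu} gives $\|m(gs)-m(g)\|\to0$. Lemma \ref{lem:average} and Theorem \ref{thm:criterion} show that $\Lambda\backslash\tilde X$ is $1$-convex.\qed

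\begin{rem}
Simple connectedness of $\tilde X$ played no role. The first assertion of the Main Theorem holds for any connected Galois covering on which a K\"ahler form has a bounded primitive, provided its group satisfies the conclusion of Proposition \ref{prop:ozawa}. Corollaries \ref{cor:jets}, \ref{cor:big} and \ref{cor:rigid}(i) then hold too, with the same proofs.
\end{rem}

\section{Proofs of Corollaries}

We begin with a construction that will be used in all three proofs. If $M$ is $1$-convex, the global sections of any line bundle $L$ on $M$ have no common zero outside the exceptional set. Indeed, the direct image of $L$ on the Stein space of which $M$ is a modification is coherent, hence globally generated by Cartan's Theorem A.

Let $E$ be the exceptional set of $Y_X$, and $p\colon Y_X\to X$ the first projection. Each fibre of $p$ is a copy of $\tilde X$. It carries an exact K\"ahler form, so it contains no compact subvariety of positive dimension. Therefore $p\colon E\to X$ is a finite map.

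The covering map identifies a neighbourhood of $\Delta$ in $Y_X$ with a neighbourhood of the diagonal in $X\times X$. Near the compact set $\Delta$, the base ideal of $p^*A^{-1}$ is generated by finitely many global sections. We thus get holomorphic sections
$$
F_i(x,y)\in A_x^{-1},\qquad i=1,\dots,N,
$$
defined near the diagonal, whose common zeros lie in $E$. The analytic subspace they define is finite over $X$ near each point of $\Delta$. Since $\Delta$ is compact, the lengths of its fibres at these points are bounded by some $k$. In particular,
\begin{equation}\label{eq:ideal}
\mathfrak m_x^k\subset\bigl(F_1(x,\cdot),\dots,F_N(x,\cdot)\bigr)\subset\mathcal O_{X,x}\qquad\text{for all }x\in X.
\end{equation}

\subsection{Proof of Corollary \ref{cor:jets}}

For a germ $f\colon(\C,0)\to X$, the function $F_i(f(0),f(\tau))$ takes its values in the fixed line $A^{-1}_{f(0)}$. So it has an intrinsic expansion
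$$
F_i\bigl(f(0),f(\tau)\bigr)=\sum_{m\ge0}P_{i,m}(f)\,\tau^m.
$$
In coordinates, $P_{i,m}(f)$ is a polynomial of weighted degree $m$ in $f'(0),\dots,f^{(m)}(0)$, whose coefficients are holomorphic in $f(0)$. For $m\le k$ it is therefore a global section of $E^{\GG}_{k,m}\otimes A^{-1}$. We have $P_{i,0}=0$, because $A^{-1}$ has no nonzero section.

Suppose $f'(0)\ne0$. Some coordinate $z$ centred at $f(0)$ is such that $z^k\circ f$ vanishes to order exactly $k$. By \eqref{eq:ideal}, some $F_i(f(0),f(\tau))$ vanishes to order at most $k$. This means that $P_{i,m}(f)\ne0$ for some $1\le m\le k$.\qed

\begin{rem}\label{rem:birational}
Let $V$ be a projective manifold birational to $X$. Since $X$ has no rational curves, the birational map $f\colon V\to X$ is a morphism. Then $V$ is weakly K\"ahler hyperbolic and $Z_V=\Exc(f)$, by \cite[Corollaries 1.2 and 1.4]{BCDT24}. If $H$ is ample on $V$ and $l$ is large, the sections of $f^*A^l\otimes H^{-1}$ have no common zero outside $\Exc(f)$. Multiplying them by the $(f^*P_{i,m})^l$ shows that $\GG(V)\subset Z_V$.
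\end{rem}

\subsection{Proof of Corollary \ref{cor:big}}

Let $V^\circ$ be the open set where $\mathcal F$ is a subbundle of $T_V$. It is connected, and its complement has codimension at least two. The pairs of nearby points lying on a common plaque form a germ of submanifold $W\subset V^\circ\times V^\circ$ along the diagonal. The normal bundle of the diagonal in $W$ is $\mathcal F$.

At a general point $f$ is an immersion, so it is nonconstant on the plaque through that point. By \eqref{eq:ideal}, some $F_i(f(v),f(v'))$ does not vanish identically on $W$. Its leading term along the diagonal is a nonzero section of $S^m\mathcal F^*\otimes f^*A^{-1}$ on $V^\circ$. Here $m\ge1$, since $F_i$ vanishes on the diagonal. This section extends to a section of the reflexive hull on $V$.

The last two assertions are the cases where $\mathcal F=T_V$ and where $\mathcal F$ has rank one. They follow from Kodaira's lemma, since $f^*A$ is big.\qed

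\subsection{Proof of Corollary \ref{cor:rigid}}

(i) Let $d$ bound the cardinality of the fibres of $p\colon E\to X$. Let $f,g\colon V\to X$ be homotopic nonconstant holomorphic maps. The map $(f,g)$ is homotopic to $(f,f)$, so it lifts to $Y_X$. The image of the lift is a compact irreducible subvariety of positive dimension, hence lies in $E$. So, once $f$ and $v\in V$ are fixed, $g(v)$ can take at most $d$ values. Distinct holomorphic maps, finite in number, take pairwise distinct values at a general point of $V$. Thus there are at most $d$ maps $g$.

(ii) The manifold $M=\Lambda\backslash\tilde X$ is connected, noncompact and $1$-convex, so its exceptional set has dimension less than $\dim X$. Every map $f$ as in the statement lifts to $M$, with image in this set. The projection of the exceptional set to $X$ is the required subvariety.

If $f$ is an embedding, then so is its lift, with the same normal bundle. The pull-back of $A^{-1}$ has a nonzero section on $M$. Its leading term along $V$ is a nonzero section of $S^mN_{V/X}^*\otimes f^*A^{-1}$, and $m\ge1$ because $f^*A$ is ample. We conclude by Kodaira's lemma.\qed

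\section{Branched coverings of ball quotients}\label{sec:examples}

A compact ball quotient has ample cotangent bundle, so jets of order one suffice in Corollary \ref{cor:jets}. Its cyclic branched coverings show that this is not the general behaviour.

\begin{thm}
Let $\Gamma<\PU(n,1)$, $n\ge2$, be a torsion free cocompact lattice, and let $k\ge1$. There is an $n$-dimensional K\"ahler hyperbolic manifold $X$ with $\pi_1(X)\simeq\Gamma$ such that:
\begin{itemize}
\item[(i)] $\Omega^1_X$ is not nef;
\item[(ii)] some regular $k$-jet is annihilated by all global sections of all the bundles $E^{\GG}_{k,m}\otimes A^{-1}$;
\item[(iii)] the exceptional set of $Y_X$ has at least $k$ irreducible components of dimension $n$ which meet $\Delta$ and differ from it.
\end{itemize}
\end{thm}

\begin{proof}
Let $S=\Gamma\backslash\mathbb B^n$. Take a very ample line bundle $L$ on $S$ and a section $s$ of $L^{k+1}$ with smooth zero divisor. Let $X$ be the smooth hypersurface $\{w^{k+1}=s\}$ in the total space of $L$, with projection $\pi\colon X\to S$ and ramification divisor $R=\{w=0\}$. By Cornalba's Lefschetz theorem for cyclic coverings branched along a smooth ample divisor \cite{Cor81}, $\pi$ induces an isomorphism on fundamental groups. The class of $\pi^*K_S$ is ample and has a bounded primitive on $\tilde X$, so $X$ is K\"ahler hyperbolic.

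Along $R$, the kernel of $d\pi$ is a subbundle of $T_X|_R$ isomorphic to the ample line bundle $L|_R$. As $\dim R\ge1$, this proves (i).

For $x\in R$ and $\xi\in L_x$, the curve $\tau\mapsto\tau\xi$ satisfies the equation of $X$ modulo $\tau^{k+1}$. It therefore defines a $k$-jet in $X$, which is regular if $\xi\ne0$. Evaluating a section of $E^{\GG}_{k,m}\otimes A^{-1}$ on these jets gives a section of $(L^{-m}\otimes A^{-1})|_R$. Such a section is zero, which proves (ii).

Finally, let $\iota$ be one of the $k$ nontrivial automorphisms of $X$ over $S$, and let $x\in R$. Since $\pi\circ\iota=\pi$ and $\pi_*$ is injective, $\iota$ acts trivially on $\pi_1(X,x)$. Hence the graph of $\iota$ lifts to a compact submanifold of $Y_X$ through the point $(x,x)\in\Delta$. It is a component of the exceptional set, because that set is finite over $X$. This proves (iii).
\end{proof}

\end{document}
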